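\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[mathscr]{euscript}
\usepackage{enumerate}
\usepackage[margin=1in,includefoot,footskip=30pt]{geometry}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\alf}{\mathscr{A}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\Y}{\mathsf{Y}}
\newcommand{\Can}{\mathsf{C}}
\newcommand{\Sig}{\mathbf{\Sigma}^1_2}
\newcommand{\Pit}{\mathbf{\Pi}^1_2}
\newcommand{\supp}{\operatorname{supp}}
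\newcommand{\rE}{\mathrel{E}}

\title{The conjugacy problem for subshifts over countable alphabets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Subshifts, infinite alphabets, Markov shifts, conjugacy, C*-algebras, Borel reducibility}
\subjclass[2020]{Primary: 37B10, 03E15. Secondary: 46L55, 46L35, 54H05}

\begin{abstract}
We show that topological conjugacy of subshifts over a countable alphabet is a complete $\Sig$ equivalence relation. For one-sided subshifts, this holds already for mixing, strongly positive recurrent Markov shifts. For two-sided subshifts, it holds already for Markov shifts. As a consequence, no Borel assignment of separable C*-algebras, with or without diagonals and gauge actions, is a complete invariant for conjugacy, and no analytic family of graph moves generates conjugacy. The same method shows that homeomorphism of Polish spaces is a complete $\Sig$ equivalence relation.
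\end{abstract}

\maketitle

\section{Introduction}

Classification up to conjugacy is the basic problem of symbolic dynamics. Over a finite alphabet, there are two well-known ways to approach it. One is combinatorial: by the work of Williams \cite{Williams}, two shifts of finite type are conjugate exactly when their graphs are related by a chain of splittings and amalgamations. The other is algebraic: by the work of Brix and Carlsen \cite{BrixCarlsen}, conjugacy of subshifts can be read from an associated separable C*-algebra together with some additional structure.

Both approaches have been carried over to infinite alphabets, but only after the problem is modified. Wagoner \cite{Wagoner} extended Williams' theory to countable Markov shifts by requiring conjugacies to be uniformly continuous. Armstrong, Brix, Carlsen and Eilers \cite{ABCE} characterised conjugacy of local homeomorphisms by means of C*-algebras, assuming local compactness. Ott, Tomforde and Willis \cite{OTW} replaced a subshift by a compactification. Most recently, Boava, de Castro, Gon\c{c}alves and van Wyk \cite{BCGW} attached a C*-algebra $\widetilde{\mathcal O}_{\X}$ to an arbitrary one-sided subshift $\X$. Over countable alphabets, they proved that this algebra, with additional data, is a complete invariant for conjugacy of the compactifications, and that it is an invariant for \emph{isometric} conjugacy of the subshifts themselves.

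This leaves the original question. A subshift over a countable alphabet is a Polish dynamical system in the product topology. Is there a theorem of Williams' type, or a complete C*-algebraic invariant, for topological conjugacy of these systems? The aim of this paper is to show that there is neither, by determining exactly how complicated the conjugacy relation is.

We compare classification problems by Borel reducibility, see \cite{Gao}. Over a finite alphabet, conjugacy is a countable Borel equivalence relation. It is universal among those for two-sided subshifts \cite{Clemens}, and it is not treeable for one-sided subshifts \cite{Li}. The familiar anti-classification theorems take place higher up, among the analytic equivalence relations. Isomorphism of ergodic transformations is analytic and not Borel \cite{FRW}. Isomorphism of separable C*-algebras and homeomorphism of compact metric spaces are complete among orbit equivalence relations of Polish groups \cite{Sabok,Zielinski}. Isomorphism of separable Banach spaces is complete among all analytic equivalence relations \cite{FLR,LR}. Without local compactness, however, the continuity of a map is a coanalytic condition, and the evident upper bound for conjugacy is $\Sig$, the next level of the projective hierarchy.

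Our main result is that this bound is attained in the strongest sense: \emph{every $\Sig$ equivalence relation is Borel reducible to conjugacy of one-sided subshifts over a countable alphabet} (Theorem~\ref{thm:one}). Conjugacy is therefore strictly more complicated than each of the problems listed above. The subshifts we use are dynamically very regular. They are mixing, finite-to-one, strongly positive recurrent Markov shifts, and they all have the same finite entropy and the same zeta function. By contrast, strongly positive recurrent Markov shifts are classified up to almost isomorphism by entropy and period \cite{BBG}.

It follows that any Borel assignment of separable C*-algebras which respects conjugacy must identify continuum many non-conjugate mixing Markov shifts. This remains true if the algebras carry distinguished subalgebras and group actions (Corollary~\ref{cor:cstar}). It also follows that no analytic family of moves generates conjugacy (Corollary~\ref{cor:moves}). Some modification of the problem, as in \cite{ABCE,BCGW,OTW,Wagoner}, is thus unavoidable.

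We prove the same completeness theorem for two-sided Markov shifts, and the construction also applies to flow equivalence and orbit equivalence (Theorem~\ref{thm:two}). The two-sided examples are not transitive, and we do not settle the transitive two-sided case. Finally, the method shows that homeomorphism of Polish spaces is a complete $\Sig$ equivalence relation (Theorem~\ref{thm:polish}). To our knowledge, it was not known whether this relation is analytic; see \cite{FLR,Gao} for background.

The proof has two steps. We first express an arbitrary $\Sig$ equivalence relation through the cosets of a subgroup $V$ of a compact Boolean group. Passing from an equivalence relation to cosets is a familiar device (compare \cite{Rosendal}). The new point is that the complement of $V$ is the projection of a $G_\delta$ set which is itself invariant under $V$. We then build a graph whose loops leave a root along a tree describing this $G_\delta$ set and return along a tree describing the group. Presenting a Markov shift by its first-return loops is standard, see \cite{BBG}. Recording a space by a discrete set that accumulates on it, and recording a sequence by the branching orders of a dendrite, are also known techniques, see \cite{CDM,Zielinski}.

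The paper is organized as follows. Section~\ref{sec:prelim} fixes terminology and proves the upper bound. Section~\ref{sec:normal} contains the normal form for $\Sig$ equivalence relations. In Section~\ref{sec:graphs} we construct the Markov shifts, and in Section~\ref{sec:conjugacy} we decide which of them are conjugate. Section~\ref{sec:applications} contains the applications to C*-algebras, graph moves and Polish spaces.

\section{Symbolic dynamics and Borel reducibility}\label{sec:prelim}

\subsection{Subshifts}
Let $\N=\{0,1,2,\ldots\}$ and let $\alf$ be a countably infinite discrete alphabet. We give $\alf^\N$ and $\alf^\Z$ the product topology and write $\sigma$ for the left shift. A \emph{one-sided subshift} is a nonempty closed set $\X\subseteq\alf^\N$ with $\sigma(\X)\subseteq\X$. A \emph{two-sided subshift} is a nonempty closed set $\X\subseteq\alf^\Z$ with $\sigma(\X)=\X$. A \emph{conjugacy} is a homeomorphism that commutes with the shifts.

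By a \emph{graph} we mean a directed graph $\Gamma$ with vertices in $\alf$ and no multiple edges, in which every vertex emits and receives an edge. We regard paths as sequences of vertices. The one-sided and two-sided infinite paths form the \emph{Markov shifts} $\X^+(\Gamma)$ and $\X(\Gamma)$. These are mixing when $\Gamma$ is strongly connected and has an edge from some vertex to itself.

Suppose that $\Gamma$ is strongly connected, and fix a vertex $o$. Let $r_m$ be the number of first-return loops at $o$ of length $m$, and put $R(t)=\sum_{m\geq1}r_mt^m$. The closed paths at $o$ have generating function $1/(1-R(t))$. If $t_0$ is the radius of convergence of this series, the (Gurevich) \emph{entropy} is $-\log t_0$. The shift is \emph{strongly positive recurrent} if $t_0>0$ and the radius of convergence of $R$ is larger than $t_0$, see \cite{BBG}.

A subshift is determined by its \emph{language}, the set of finite words that occur in it. A nonempty set of words is the language of a one-sided subshift exactly when it is closed under subwords and each of its words extends to the right. For two-sided subshifts, we also require extensions to the left. These are $G_\delta$ conditions in the Cantor space of all sets of words, so the subshifts of either kind form a Polish space. The Markov shifts form a Borel subset, and mixing, strong positive recurrence and finiteness of in-degrees are Borel conditions on a graph.

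\subsection{Equivalence relations}
Our reference for descriptive set theory is \cite{Kechris}. A subset of a standard Borel space is \emph{analytic} if it is a projection of a Borel set, and \emph{coanalytic} if its complement is analytic. It is $\Sig$ if it is a projection of a coanalytic set, and $\Pit$ if its complement is $\Sig$. All four classes are closed under Borel preimages and countable unions and intersections. Analytic sets are both $\Sig$ and $\Pit$, and $\Pit$ is closed under universal quantification over a Polish space. The Cantor space $\Can=\{0,1\}^\N$ has a $\Sig$ subset that is not $\Pit$ \cite[Section~37]{Kechris}.

\begin{definition}
Let $E$ and $E'$ be equivalence relations on standard Borel spaces. A \emph{Borel reduction} of $E$ to $E'$ is a Borel map $f$ such that $x\rE y$ if and only if $f(x)\mathrel{E'}f(y)$. We call $E'$ a \emph{complete $\Sig$ equivalence relation} if it is $\Sig$ and every $\Sig$ equivalence relation has a Borel reduction to $E'$.
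\end{definition}

Every standard Borel space is isomorphic to a Borel subset of $\Can$, and an equivalence relation on that subset can be extended by equality. Hence it is enough to reduce equivalence relations on $\Can$.

As usual, we parametrise Polish spaces by the nonempty closed subsets of $\R^\N$, with the Effros Borel structure. The following upper bound is routine.

\begin{proposition}\label{prop:upper}
Homeomorphism of Polish spaces, conjugacy of one-sided subshifts and conjugacy of two-sided subshifts are $\Sig$.
\end{proposition}

\begin{proof}
Let $(a_n)_{n\geq1}$ and $(b_n)_{n\geq1}$ be dense sequences in complete metric spaces $Y$ and $Y'$. Call them \emph{matched} if, for every sequence of indices $(n_k)$, the sequence $(a_{n_k})$ is Cauchy if and only if $(b_{n_k})$ is. This is a coanalytic condition. For matched sequences, the rule $\lim a_{n_k}\mapsto\lim b_{n_k}$ is well defined and bijective, as we see by interleaving sequences of indices. A diagonal argument shows that it is a homeomorphism. Conversely, a homeomorphism sends a dense sequence to a matched one. Thus $Y$ and $Y'$ are homeomorphic exactly when they have matched dense sequences. Being a dense sequence in a given closed set is a Borel condition, so this statement is $\Sig$. For conjugacy, add the conditions $a_{2n}=\sigma(a_n)$ and $b_{2n}=\sigma(b_n)$.
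\end{proof}

\section{A normal form for $\Sig$ equivalence relations}\label{sec:normal}

\subsection{Measures with values in $\F_2$}
Put $\Lambda=\Can^3$. Let $G$ be the group of finitely additive functions from the clopen subsets of $\Lambda$ to the field $\F_2$, with the topology of pointwise convergence. Let $H$ be the corresponding group for $\Can$. Both are compact, metrisable, totally disconnected groups in which $g+g=0$.

For $n\geq1$, set
\[
\Lambda_n=(\{0,1\}^n)^3,\qquad G_n=\F_2^{\Lambda_n},\qquad H_n=\F_2^{\{0,1\}^n}.
\]
Evaluation on the cylinders of length $n$ gives surjections $g\mapsto g|n$, which identify $G$ with $\varprojlim G_n$ and $H$ with $\varprojlim H_n$. We use the same notation for the connecting maps.

Points $e\in\Lambda$ and $x\in\Can$ give Dirac measures $\delta_e\in G$ and $\delta_x\in H$. They depend continuously on the point, and distinct Dirac measures are linearly independent. Define a continuous homomorphism $\partial:G\to H$ by
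\[
(\partial g)(U)=g(U\times\Can\times\Can)+g(\Can\times U\times\Can).
\]
Then $\partial\delta_{(x,y,\alpha)}=\delta_x+\delta_y$, and $\partial$ induces homomorphisms $\partial_n:G_n\to H_n$. For $x\in\Can$, we define the \emph{label} of $g\in G$ by
\[
\lambda_x(g)=\partial g+\delta_x\in H.
\]
For $g\in G_n$ we likewise put $\lambda_x(g)=\partial_ng+\delta_x|n\in H_n$.

The \emph{support} $\supp g$ of $g\in G$ is the set of $e\in\Lambda$ such that every neighbourhood of $e$ contains a clopen set $U$ with $g(U)=1$.

\begin{lemma}\label{lem:support}
The following hold.
\begin{enumerate}[(i)]
\item An element $g\in G$ has finite support if and only if it is a finite sum of Dirac measures. In that case $g=\sum_{e\in\supp g}\delta_e$.
\item If $e\neq e'$, then $e\in\supp(g+\delta_{e'})$ if and only if $e\in\supp g$.
\item The sets $\{(g,e):e\in\supp g\}$ and $\{g:\supp g\text{ is infinite}\}$ are $G_\delta$.
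\end{enumerate}
\end{lemma}

\begin{proof}
By compactness and additivity, $g$ vanishes on every clopen set that misses $\supp g$. Suppose that $\supp g$ is finite, and choose disjoint clopen neighbourhoods $U_e$ of its points. For a clopen set $U\subseteq U_e$, we have $g(U)=0$ if $e\notin U$, and $g(U)=g(U_e)$ if $e\in U$. Since $e\in\supp g$, this forces $g(U_e)=1$. Hence $g=\sum_{e\in\supp g}\delta_e$. The converse in (i) is clear, and (ii) holds because small neighbourhoods of $e$ miss $e'$.

For each $n$, consider the pairs $(g,e)$ such that the cylinder of length $n$ around $e$ contains a clopen set $U$ with $g(U)=1$. They form an open set, and the first set in (iii) is the intersection of these open sets. By (i), the complement of the second set is the union over $k\geq0$ of the compact sets $\{\delta_{e_1}+\cdots+\delta_{e_k}:e_1,\ldots,e_k\in\Lambda\}$.
\end{proof}

\subsection{The normal form}
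Let $\Omega=(\Lambda\times\Can)\sqcup\{*\}$, where $*$ is an isolated point. Put $K=G\times\Omega$, and let $\pi:K\to G$ be the projection. The group $G$ acts on $K$ by $v+(g,\omega)=(v+g,\omega)$.

\begin{proposition}\label{prop:normal}
Let $E$ be a $\Sig$ equivalence relation on $\Can$. There exist a subgroup $V\subseteq G$ and a $G_\delta$ set $W\subseteq K$ such that
\begin{enumerate}[(i)]
\item $x\rE y$ if and only if $\delta_x+\delta_y\in\partial V$;
\item $v+W=W$ for every $v\in V$;
\item $\pi(W)=G\setminus V$.
\end{enumerate}
\end{proposition}

\begin{proof}
The Baire space is homeomorphic to a $G_\delta$ subset of $\Can$. Hence there is a coanalytic set $P\subseteq\Lambda$ such that
\[
x\rE y\iff(x,y,\alpha)\in P\text{ for some }\alpha\in\Can.
\]
For the same reason, there is a $G_\delta$ set $Q\subseteq\Lambda\times\Can$ whose projection to $\Lambda$ is $\Lambda\setminus P$. Let $V$ be the subgroup generated algebraically by $\{\delta_e:e\in P\}$, and put
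\[
W=\{(g,(e,\beta)):e\in\supp g,\ (e,\beta)\in Q\}\ \cup\ \{(g,*):\supp g\text{ is infinite}\}.
\]
By Lemma~\ref{lem:support}(iii), $W$ is $G_\delta$.

(i) The group $\partial V$ is generated by the elements $\delta_x+\delta_y$ with $x\rE y$. Each of its members is therefore a finite sum of distinct Dirac measures with an even number of points in every $E$-class. For $x\neq y$, the element $\delta_x+\delta_y$ has this form only if $x\rE y$.

(ii) It suffices to treat $v=\delta_{e'}$ with $e'\in P$. If $(e,\beta)\in Q$, then $e\notin P$, and so $e\neq e'$. By Lemma~\ref{lem:support}(ii), adding $\delta_{e'}$ to $g$ changes neither whether $e\in\supp g$ nor whether $\supp g$ is infinite.

(iii) We have $g\notin\pi(W)$ exactly when $\supp g$ is finite and contained in $P$. By Lemma~\ref{lem:support}(i), this means that $g\in V$.
\end{proof}

We will use (i) through the following reformulation, which is immediate from the definition of the labels.

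\begin{corollary}\label{cor:criterion}
If $x\rE y$, then there is $v\in V$ such that $\lambda_y(v+g)=\lambda_x(g)$ for all $g\in G$. Conversely, if $\lambda_y(v)=\lambda_x(0)$ for some $v\in V$, then $x\rE y$.
\end{corollary}

\section{Markov shifts associated with an equivalence relation}\label{sec:graphs}

In this section and the next, we fix a $\Sig$ equivalence relation $E$ on $\Can$, together with $V$ and $W$ as in Proposition~\ref{prop:normal}.

\subsection{Cells}
For $n\geq1$, put $\Omega_n=(\Lambda_n\times\{0,1\}^n)\sqcup\{*\}$ and $K_n=G_n\times\Omega_n$. Then $K=\varprojlim K_n$. We call $s\in K_n$ a \emph{cell} of \emph{depth} $|s|=n$, identify it with the corresponding clopen subset of $K$, and write $\pi(s)\in G_n$ for its first coordinate. Let $S$ be the set of all cells. Any two cells are nested or disjoint, and translation by an element of $G$ permutes the cells of each depth.

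For $z\in K$, let $z|n$ be the cell of depth $n$ that contains $z$. We write $s_k\to z$ if, for each $n$, we have $s_k\subseteq z|n$ for all large $k$. Similarly, for $g_k\in\bigsqcup_nG_n$ and $g\in G$, we write $g_k\to g$ if, for each $n$, the restriction $g_k|n$ is defined and equal to $g|n$ for all large $k$.

Write $W=\bigcap_{j\geq1}O_j$, where $O_1\supseteq O_2\supseteq\cdots$ are open. Let $A_j$ be the set of cells that are maximal, under inclusion, among the cells of depth at least $j$ contained in $O_j$. Then $A_j$ is a partition of $O_j$, and every member of $A_{j+1}$ lies in a unique member of $A_j$.

For $z\in W$, let $c_j(z)$ be the member of $A_j$ that contains $z$. Since $|c_j(z)|\geq j$, these cells form a neighbourhood base at $z$. For a cell $s$, let $j(s)$ be the largest $j$ such that $s$ lies in a member of $A_j$, with $j(s)=0$ if there is no such $j$. Then $j(s)\leq|s|$. For $1\leq j\leq j(s)$, let $c_j(s)$ be the member of $A_j$ that contains $s$.

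\subsection{The graphs $\Gamma_x$}
Fix an injective map $\ell$ from $\bigsqcup_nH_n$ to the odd positive integers such that $\ell(\eta)\geq|K_n|$ for $\eta\in H_n$. Note that $|K_n|\geq2n+2$. For $x\in\Can$ and $s\in S$, put
\[
\ell_x(s)=\ell\bigl(\lambda_x(\pi(s))\bigr).
\]

\begin{definition}\label{def:graph}
For $x\in\Can$, the graph $\Gamma_x$ has the following vertices:
\begin{enumerate}[(i)]
\item a \emph{root} $o$;
\item an \emph{outward} vertex $(j,c)$ for each $j\geq1$ and $c\in A_j$;
\item a \emph{bridge} vertex $\langle s,i\rangle$ for each $s\in S$ and $j(s)<i<\ell_x(s)-|s|$;
\item an \emph{inward} vertex $g$ for each $g\in\bigsqcup_{n\geq1}G_n$.
\end{enumerate}
For a cell $s$, write $n=|s|$, $j=j(s)$, $m=\ell_x(s)$ and $g=\pi(s)$, and define the word
\[
\gamma_x(s)=o\ (1,c_1(s))\cdots(j,c_j(s))\ \langle s,j+1\rangle\cdots\langle s,m-n-1\rangle\ (g|n)\cdots(g|1).
\]
The edges of $\Gamma_x$ are $o\to o$ and the pairs of consecutive letters in the words $\gamma_x(s)\,o$, for $s\in S$. We put $\X_x=\X^+(\Gamma_x)$.
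\end{definition}

We number the letters of a word from $0$. The word $\gamma_x(s)$ has length $\ell_x(s)$, and it contains a bridge vertex because $\ell_x(s)\geq2|s|+2$. Every vertex occurs in one of these words; for instance, $(j,c)$ occurs in $\gamma_x(c)$.

The outward vertices form a tree directed away from $o$, and the inward vertices form a tree directed towards $o$. For each cell there is one bridge from the first tree to the second. Thus the first-return loops at $o$ are the loop of length one and the words $\gamma_x(s)$. An infinite path that leaves $o$ and never returns stays among the outward vertices. It then describes a nested sequence of cells $c_j\in A_j$, which shrinks to a point of $W$. So these paths are exactly the \emph{rays}
\[
\rho(z)=o\ (1,c_1(z))\ (2,c_2(z))\cdots,\qquad z\in W.
\]
We write $p=ooo\cdots$ for the fixed point.

\begin{lemma}\label{lem:converge}
Let $z\in W$ and let $(s_k)$ be a sequence of cells. Then $\gamma_x(s_k)p\to\rho(z)$ in $\X_x$ if and only if $s_k\to z$.
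\end{lemma}

\begin{proof}
The paths $\gamma_x(s)p$ and $\rho(z)$ agree in positions $0,\ldots,j$ exactly when $s\subseteq c_j(z)$. The cells $c_j(z)$ form a neighbourhood base at $z$.
\end{proof}

\begin{proposition}\label{prop:properties}
The map $x\mapsto\X_x$ is continuous. Each $\X_x$ is a mixing, finite-to-one, strongly positive recurrent Markov shift. Its entropy and its zeta function depend neither on $x$ nor on $E$.
\end{proposition}

\begin{proof}
We use one alphabet for all $x$, consisting of the root, the outward and inward vertices, and all symbols $\langle s,i\rangle$. Whether a given word is a path in $\Gamma_x$ depends on finitely many coordinates of $x$. This proves continuity.

The graph is strongly connected and has the edge $o\to o$, so $\X_x$ is mixing. The number of $\sigma$-preimages of $\xi\in\X_x$ is the in-degree of $\xi_0$, which is
\begin{equation}\label{eq:degrees}
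\begin{cases}
1&\text{if $\xi_0$ is an outward or bridge vertex},\\
|G_1|+1&\text{if }\xi_0=o,\\
|G_{n+1}|/|G_n|+|\Omega_n|&\text{if }\xi_0\in G_n.
\end{cases}
\end{equation}
In particular, $\sigma$ is finite-to-one.

Call $\eta\in H_n$ \emph{even} or \emph{odd} according to the sum of its coordinates. The image of $\partial_n$ is the set of even vectors, and $\delta_x|n$ is odd. Hence $\lambda_x$ maps $G_n$ onto the odd vectors, with fibres of size $|\ker\partial_n|$. It follows that the first-return loops at $o$ are counted by
\[
R(t)=t+\sum_{n\geq1}\ \sum_{\eta\in H_n\text{ odd}}|\Omega_n|\,|\ker\partial_n|\,t^{\ell(\eta)},
\]
which involves neither $x$ nor $E$. The coefficient of $t^m$ is at most $m$, and infinitely many coefficients are nonzero. So $R$ has radius of convergence $1$, and $R(t_0)=1$ for a unique $t_0\in(0,1)$. The entropy is $-\log t_0$, and the shift is strongly positive recurrent. Every cycle passes through $o$, so the zeta function is $1/(1-R(t))$.
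\end{proof}

\subsection{The graphs $\Gamma'_x$}
For two-sided shifts, we will not be able to recover labels from the lengths of loops. We therefore use a variant of $\Gamma_x$.

\begin{definition}
The graph $\Gamma'_x$ is obtained from $\Gamma_x$ in two steps.
\begin{enumerate}[(i)]
\item Replace $o$ by two vertices $o^-$ and $o^+$, each with an edge to itself. The other edges that started at $o$ now start at $o^-$, and the other edges that ended at $o$ now end at $o^+$.
\item For each $n$ and each odd $\eta\in H_n$, add a vertex $u_\eta$ with an edge to itself. For each $g\in G_n$ with $\lambda_x(g)=\eta$ and each $1\leq i\leq\ell(\eta)$, add a vertex $[g,i]$ and edges $u_\eta\to[g,i]\to g$.
\end{enumerate}
We put $\Y_x=\X(\Gamma'_x)$.
\end{definition}

As before, $x\mapsto\Y_x$ is continuous. In $\Gamma'_x$, we read $\gamma_x(s)$ and $\rho(z)$ with $o^-$ as their first letter.

\section{The conjugacy relation}\label{sec:conjugacy}

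We first turn translations by elements of $V$ into conjugacies. Such a translation need not preserve the partitions $A_j$, so the conjugacy need not be uniformly continuous. What makes it continuous is the invariance of $W$.

\begin{proposition}\label{prop:forward}
If $x\rE y$, then $\X_x$ is conjugate to $\X_y$ and $\Y_x$ is conjugate to $\Y_y$.
\end{proposition}

\begin{proof}
Take $v\in V$ as in Corollary~\ref{cor:criterion}. For $g\in G_n$, write $v+g$ for $(v|n)+g$. Then $\ell_y(v+s)=\ell_x(s)$ for every cell $s$. Also, $v+z\in W$ for every $z\in W$, by Proposition~\ref{prop:normal}(ii).

Let $\xi=\xi_0\xi_1\cdots$ be a one-sided infinite path in $\Gamma_x$ or $\Gamma'_x$. We define a vertex $\Phi(\xi)$ of $\Gamma_y$ or $\Gamma'_y$, respectively, in three cases.
\begin{enumerate}[(a)]
\item If $\xi_0$ is one of $o$, $o^-$, $o^+$, $u_\eta$, put $\Phi(\xi)=\xi_0$. If $\xi_0$ is an inward vertex $g$, put $\Phi(\xi)=v+g$. If $\xi_0=[g,i]$, put $\Phi(\xi)=[v+g,i]$.
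\item Suppose that $\xi_0$ is an outward or bridge vertex and that $\xi$ contains a bridge vertex. Let $s$ be the cell of the first bridge vertex in $\xi$. Then $\xi$ begins with the final segment of $\gamma_x(s)$ that starts at some position $i\geq1$. Let $\Phi(\xi)$ be the letter of $\gamma_y(v+s)$ in position $i$.
\item Otherwise, $\xi=\sigma^i\rho(z)$ for a unique $i\geq1$ and a unique $z\in W$. Put $\Phi(\xi)=(i,c_i(v+z))$.
\end{enumerate}
For a one-sided or two-sided path $\xi$, define $h(\xi)_m=\Phi(\xi_m\xi_{m+1}\cdots)$. Clearly $h$ commutes with the shifts.

The words $\gamma_x(s)$ and $\gamma_y(v+s)$ have the same length, and the last $|s|$ letters of the second are the translates by $v$ of those of the first. Thus $h$ replaces each $\gamma_x(s)$ by $\gamma_y(v+s)$ and each $\rho(z)$ by $\rho(v+z)$, and it does the same to their final segments. On the remaining letters it acts by (a), which respects edges because $\lambda_y(v+g)=\lambda_x(g)$. Hence $h(\xi)$ is a path. Since $v+v=0$, the same construction with $x$ and $y$ interchanged gives the inverse of $h$.

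By symmetry, it remains to show that $\Phi$ is locally constant. In case (a), $\Phi(\xi)$ is determined by $\xi_0$. In case (b), it is determined by the initial segment of $\xi$ that ends at the first bridge vertex.

In case (c), put $c=c_i(v+z)$ and $J=|c|$, so that $J\geq i$. The cell $v+c_J(z)$ contains $v+z$ and has depth at least $J$. Therefore
\[
v+c_J(z)\subseteq c.
\]
Let $\xi'$ be a path that agrees with $\xi$ up to the vertex $(J,c_J(z))$. There are two possibilities. Either $\xi'=\sigma^i\rho(z')$ with $z'\in c_J(z)$, or $\xi'$ begins with the segment of $\gamma_x(s)$ starting at position $i$, for a cell $s\subseteq c_J(z)$. In the first case $v+z'\in c$, and in the second $v+s\subseteq c$. As $c\in A_i$, both give $\Phi(\xi')=(i,c)=\Phi(\xi)$.
\end{proof}

\subsection{One-sided subshifts}

\begin{theorem}\label{thm:one}
For $x,y\in\Can$, the shifts $\X_x$ and $\X_y$ are conjugate if and only if $x\rE y$. Consequently, conjugacy of one-sided subshifts over a countable alphabet is a complete $\Sig$ equivalence relation. So is its restriction to the mixing, finite-to-one, strongly positive recurrent Markov shifts.
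\end{theorem}

\begin{proof}
In view of Propositions~\ref{prop:upper}, \ref{prop:properties} and \ref{prop:forward}, we only have to show that the existence of a conjugacy $h:\X_x\to\X_y$ implies $x\rE y$.

The map $h$ preserves the number of preimages of a point. Since $|G_n|=2^{8^n}$, the values listed in \eqref{eq:degrees} are pairwise distinct, also for different $n$. As $h$ commutes with the shifts, we obtain, for all $\xi\in\X_x$, $m\geq0$ and $n\geq1$,
\begin{equation}\label{eq:types}
h(\xi)_m=o\iff\xi_m=o,\qquad h(\xi)_m\in G_n\iff\xi_m\in G_n.
\end{equation}
In particular, $h(p)=p$. For $g\in G_n$, write $\tau(g)=(g|n)\cdots(g|1)\,p$. The following three families of points are described by the properties in \eqref{eq:types}.
\begin{itemize}
\item The points $\gamma_x(s)p$ with $\ell_x(s)=m$ are those whose letters differ from $o$ exactly in positions $1,\ldots,m-1$.
\item The rays $\rho(z)$ are those whose only letter $o$ is in position $0$.
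\item The points $\tau(g)$ with $g\in G_n$ are those that start in $G_n$ and have the letter $o$ in all positions from $n$ on.
\end{itemize}
Hence there are bijections $\theta_S:S\to S$, $\theta_W:W\to W$ and $\varphi_n:G_n\to G_n$ such that
\[
h(\gamma_x(s)p)=\gamma_y(\theta_S(s))p,\qquad h(\rho(z))=\rho(\theta_W(z)),\qquad h(\tau(g))=\tau(\varphi_n(g)),
\]
and $\ell_y(\theta_S(s))=\ell_x(s)$. For $g\in G_{n+1}$ we have $\sigma(\tau(g))=\tau(g|n)$. So the maps $\varphi_n$ are compatible, and they define a bijection $\varphi:G\to G$.

Let $s$ be a cell of depth $n$, and put $m=\ell_x(s)$. Since $\ell$ is injective, $\theta_S(s)$ has depth $n$ and $\lambda_y(\pi(\theta_S(s)))=\lambda_x(\pi(s))$. Applying $h$ to the identity $\sigma^{m-n}(\gamma_x(s)p)=\tau(\pi(s))$ gives
\begin{equation}\label{eq:cells}
\pi(\theta_S(s))=\varphi_n(\pi(s)).
\end{equation}
Every element of $G_n$ is of the form $\pi(s)$. Thus $\lambda_y\circ\varphi_n=\lambda_x$ on $G_n$ for all $n$, and so $\lambda_y\circ\varphi=\lambda_x$ on $G$.

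Now let $z\in W$. By Lemma~\ref{lem:converge} and the continuity of $h$, we have $\theta_S(z|n)\to\theta_W(z)$. Together with \eqref{eq:cells}, this gives $\pi(\theta_W(z))=\varphi(\pi(z))$. Since $\theta_W$ is onto, $\varphi$ maps $\pi(W)=G\setminus V$ onto itself. As $\varphi$ is a bijection, $\varphi(V)=V$. Therefore $\varphi(0)\in V$ and $\lambda_y(\varphi(0))=\lambda_x(0)$. By Corollary~\ref{cor:criterion}, $x\rE y$.
\end{proof}

\begin{remark}
The obstruction in Theorem~\ref{thm:one} is purely topological. For arbitrary $x,y\in\Can$, take $v=\delta_{(x,y,x)}$, which need not lie in $V$. Define $h$ as in Proposition~\ref{prop:forward}, except that $\Phi(\xi)=\xi_0$ in case (c). This gives a Borel bijection $\X_x\to\X_y$ that commutes with the shifts.
\end{remark}

\subsection{Two-sided subshifts}
The \emph{orbit space} of a two-sided subshift $\Y$ is the set $\Y/\sigma$ of orbits, with the quotient topology. The quotient map is open. Hence a sequence of orbits converges to the orbit of $\xi$ if and only if we can choose points in these orbits that converge to $\xi$.

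An \emph{orbit equivalence} is a homeomorphism that maps orbits onto orbits. A \emph{flow equivalence} is a homeomorphism of the suspensions that maps flow lines onto flow lines and preserves their direction. Conjugacy implies both, and each of them induces a homeomorphism of the orbit spaces.

\begin{theorem}\label{thm:two}
For $x,y\in\Can$, the following are equivalent:
\begin{enumerate}[(i)]
\item $x\rE y$;
\item $\Y_x$ and $\Y_y$ are conjugate;
\item $\Y_x/\sigma$ and $\Y_y/\sigma$ are homeomorphic.
\end{enumerate}
Consequently, conjugacy of two-sided subshifts over a countable alphabet is a complete $\Sig$ equivalence relation, and so is its restriction to Markov shifts. Moreover, every $\Sig$ equivalence relation is Borel reducible to flow equivalence, and to orbit equivalence, of two-sided Markov shifts.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:forward} gives (i)$\Rightarrow$(ii), and (ii)$\Rightarrow$(iii) is clear. The last assertions follow from the equivalences and Proposition~\ref{prop:upper}. We prove (iii)$\Rightarrow$(i).

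The fixed points of $\Y_x$ are the constant paths $p^-$, $p^+$ and $p_\eta$ at $o^-$, $o^+$ and $u_\eta$. The other orbits are listed below. The closure of each of them consists of the orbit itself and the fixed points in the last column.
\[
\begin{array}{lll}
w(s),\ s\in S: & \cdots o^-o^-\,\gamma_x(s)\,o^+o^+\cdots & p^-,\ p^+\\[2pt]
w(z),\ z\in W: & \cdots o^-o^-\,\rho(z) & p^-\\[2pt]
w(g),\ g\in G: & \cdots(g|2)(g|1)\,o^+o^+\cdots & p^+\\[2pt]
w(g,i),\ g\in G_n: & \cdots u_\eta u_\eta\,[g,i]\,(g|n)\cdots(g|1)\,o^+o^+\cdots\quad & p_\eta,\ p^+
\end{array}
\]
In the last row, $\eta=\lambda_x(g)$ and $1\leq i\leq\ell(\eta)$.

Let $\Theta:\Y_x/\sigma\to\Y_y/\sigma$ be a homeomorphism. The closed points of the orbit space are the fixed points. Each of $p^-$ and $p^+$ lies in the closure of infinitely many other orbits. For odd $\eta\in H_n$, the point $p_\eta$ lies in the closure of exactly $\ell(\eta)|\ker\partial_n|$ other orbits. This number determines $\eta$, because $\ell(\eta)$ is odd, $|\ker\partial_n|$ is a power of two, and $\ell$ is injective. Hence $\Theta(p_\eta)=p_\eta$. Of the two points $p^\pm$, only $p^+$ shares an orbit closure with some $p_\eta$. Hence $\Theta(p^\pm)=p^\pm$.

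It follows that $\Theta$ preserves each row of the table. The first three rows give bijections $\theta_S:S\to S$, $\theta_W:W\to W$ and $\varphi:G\to G$. In the last row, $\Theta(w(g,i))=w(g',i')$ with $\lambda_y(g')=\lambda_x(g)$.

For $z\in W$ and $g\in G$, convergence in the orbit space is given by
\begin{align*}
w(s_k)\to w(z)&\iff s_k\to z,\\
w(s_k)\to w(g)&\iff\pi(s_k)\to g,\\
w(g_k,i_k)\to w(g)&\iff g_k\to g.
\end{align*}
Indeed, orbits converging to $w(z)$ must eventually pass through each vertex $(j,c_j(z))$, and orbits converging to $w(g)$ must eventually pass through each vertex $g|n$. Conversely, orbits with the first property converge to $w(z)$ when we align them at their last letter $o^-$. Orbits with the second converge to $w(g)$ when we align them at their first letter $o^+$.

Let $g\in G$, and write $\Theta(w(g|n,1))=w(g_n,i_n)$. Since $w(g|n,1)\to w(g)$, we get $g_n\to\varphi(g)$. As $\lambda_y(g_n)=\lambda_x(g|n)$ for all $n$, we conclude that $\lambda_y(\varphi(g))=\lambda_x(g)$.

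Let $z\in W$. The sequence $w(z|n)$ converges both to $w(z)$ and to $w(\pi(z))$. Hence $\theta_S(z|n)\to\theta_W(z)$ and $\pi(\theta_S(z|n))\to\varphi(\pi(z))$, so that $\pi(\theta_W(z))=\varphi(\pi(z))$. As in the proof of Theorem~\ref{thm:one}, it follows that $\varphi(V)=V$. Corollary~\ref{cor:criterion}, applied to $\varphi(0)$, gives $x\rE y$.
\end{proof}

\section{Applications}\label{sec:applications}

\subsection{Invariants and moves}
Let $\mathcal M$ be the standard Borel space of one-sided mixing Markov shifts over $\alf$. The next theorem shows that simpler relations fail badly to approximate conjugacy, from either side.

\begin{theorem}\label{thm:approx}
Let $\sim$ be an equivalence relation on $\mathcal M$.
\begin{enumerate}[(i)]
\item Suppose that $\sim$ is $\Pit$ and that conjugate shifts are $\sim$-equivalent. Then some $\sim$-class contains continuum many pairwise non-conjugate shifts.
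\item Suppose that $\sim$ is analytic and that $\sim$-equivalent shifts are conjugate. Then some conjugacy class contains continuum many pairwise $\sim$-inequivalent shifts.
\end{enumerate}
In both cases, the shifts can be taken to be finite-to-one and strongly positive recurrent, with a common entropy and zeta function.
\end{theorem}

\begin{proof}
Choose a $\Sig$ set $B\subseteq\Can$ that is not $\Pit$. On $\Can\times\Can\cong\Can$, define a $\Sig$ equivalence relation by
\[
(b,a)\rE(b',a')\iff b=b'\text{ and }(a=a'\text{ or }b\in B).
\]
Let $\X_{b,a}$ be the associated shifts. By Theorem~\ref{thm:one}, the shifts $\X_{b,a}$, $a\in\Can$, are all conjugate if $b\in B$, and they are pairwise non-conjugate if $b\notin B$.

In case (i), the set $\{b:\X_{b,a}\sim\X_{b,a'}\text{ for all }a,a'\}$ is $\Pit$ and contains $B$. So it contains some $b\notin B$. In case (ii), the set $\{b:\X_{b,a}\sim\X_{b,a'}\text{ for some }a\neq a'\}$ is analytic and contained in $B$. So it omits some $b\in B$. In each case, $(\X_{b,a})_{a\in\Can}$ is the required family.
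\end{proof}

We parametrise separable C*-algebras by generating sequences of operators on $\ell^2(\N)$, as in \cite{FTT}. By a \emph{decorated} C*-algebra we mean a separable C*-algebra with a sequence of C*-subalgebras and a sequence of automorphisms. The subalgebras are given by generating sequences, and the automorphisms by their values on the generators. Isomorphisms are required to respect both sequences. This covers diagonals and other distinguished commutative subalgebras. It also covers gauge actions, since a continuous circle action is determined by a countable dense subgroup.

\begin{corollary}\label{cor:cstar}
Let $\X\mapsto\mathcal O(\X)$ be a Borel assignment of decorated C*-algebras to the shifts in $\mathcal M$, such that conjugate shifts have isomorphic images. Then there are continuum many pairwise non-conjugate shifts in $\mathcal M$ whose images are all isomorphic.
\end{corollary}

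\begin{proof}
An isomorphism of decorated C*-algebras is specified by the images of the generators, subject to countably many Borel conditions. Thus isomorphism is analytic, and so is the relation $\mathcal O(\X)\cong\mathcal O(\X')$ on $\mathcal M$. Apply Theorem~\ref{thm:approx}(i).
\end{proof}

The same proof applies to countable groups, modules or ordered groups in place of C*-algebras. Since Theorem~\ref{thm:approx}(i) allows $\Pit$ relations, it also excludes characterisations that ask for a suitable isomorphism for every value of a parameter in a Polish space.

\begin{corollary}\label{cor:moves}
No analytic binary relation on the space of one-sided subshifts generates conjugacy as an equivalence relation. The same holds for $\mathcal M$, for two-sided subshifts and for two-sided Markov shifts.
\end{corollary}

\begin{proof}
The equivalence relation generated by an analytic relation is analytic. By Theorems~\ref{thm:one} and \ref{thm:two}, the non-analytic relation $E$ in the proof of Theorem~\ref{thm:approx} is Borel reducible to conjugacy on each of these spaces.
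\end{proof}

For example, any move specified by countably many matrices over $\N$, subject to Borel conditions, defines an analytic relation. This includes splittings and amalgamations performed at infinitely many vertices at once.

\begin{remark}
The relation $L[x]=L[y]$ of equiconstructibility is $\Sig$, see \cite[Chapter~25]{Jech}. Applying Theorem~\ref{thm:one} to it gives a definable continuous family of mixing Markov shifts whose members are all conjugate if and only if every real is constructible. If ZFC is consistent, it does not decide this statement.
\end{remark}

\subsection{Homeomorphism of Polish spaces}
We finish with a second use of Proposition~\ref{prop:normal}. Here connected components take the place of the dynamics.

\begin{theorem}\label{thm:polish}
Homeomorphism of Polish spaces is a complete $\Sig$ equivalence relation. Every $\Sig$ equivalence relation has a Borel reduction to it whose values are one-dimensional spaces.
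\end{theorem}

\begin{proof}
The upper bound is Proposition~\ref{prop:upper}. Let $E$, $V$ and $W$ be as in Proposition~\ref{prop:normal}. Enumerate the clopen subsets of $\Can$ as $U_1,U_2,\ldots$. For $\eta\in H$, regard $\eta_k=\eta(U_k)$ as an integer in $\{0,1\}$.

Let $D$ be the compact planar tree-like set obtained from $[0,1]$ by attaching, for each $k\geq1$, exactly $2k+1$ straight segments of length at most $2^{-k}$ at the point $2^{-k}$. The segments are disjoint from each other and from $[0,1]$, except at their base points. Single out one segment for each $k$, and let $I_k$ be that segment without its base point. The set $I_k$ is open in $D$. For $\eta\in H$, put
\[
D_\eta=D\setminus\bigcup_{k:\,\eta_k=0}I_k.
\]
Removing $2^{-k}$ from $D_\eta$ leaves $2k+2+\eta_k$ components, and removing any other point leaves at most two. Hence the homeomorphism type of $D_\eta$ determines $\eta$.

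Let $F$ be the compact cone over $\Omega\times\Can$. We write its points other than the apex as $(\omega,a,t)$, with $0<t\leq1$. Let $Z$ be the one-dimensional compact metrisable space obtained by gluing the apex of $F$ to $0\in D$. Inside $G\times Z$, put
\[
T=\{(g,(\omega,a,t)):(g,\omega)\in W,\ a\in\Can,\ 0<t\leq1\}.
\]
The set $M=(G\times D)\cup T$ is $G_\delta$ in $G\times Z$, so it is a one-dimensional Polish space. For $x\in\Can$, define
\[
M_x=\{(g,d):g\in G,\ d\in D_{\lambda_x(g)}\}\cup T.
\]
Its complement in $M$ is the union of the open sets $\{g:\lambda_x(g)_k=0\}\times I_k$, so $M_x$ is closed in $M$. For each point of $M$, the set of $x$ such that $M_x$ contains it is clopen. Hence, for each open set $U\subseteq M$, the set $\{x:M_x\cap U\neq\emptyset\}$ is open. After we fix a closed embedding of $M$ into $\R^\N$, the map $x\mapsto M_x$ is therefore Borel.

Suppose that $x\rE y$, and take $v$ as in Corollary~\ref{cor:criterion}. Since $v+W=W$, translation by $v$ in the first coordinate is a homeomorphism from $M_x$ onto $M_y$.

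Conversely, suppose that $M_x$ and $M_y$ are homeomorphic. The group $G$ is totally disconnected and the fibres over its points are path connected, so these fibres are the connected components. For $g\in V$, the fibre of $M_y$ over $g$ is $D_{\lambda_y(g)}$, because $g\notin\pi(W)$. For $g\notin V$, the fibre contains the cone over $\{\omega\}\times\Can$ for some $\omega$, and removing the apex from the fibre leaves uncountably many components. Such a fibre is not homeomorphic to any $D_\eta$.

The fibre of $M_x$ over $0$ is $D_{\lambda_x(0)}$. It must therefore be mapped onto the fibre of $M_y$ over some $v\in V$, and then $\lambda_y(v)=\lambda_x(0)$. By Corollary~\ref{cor:criterion}, $x\rE y$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ABCE} B.~Armstrong, K.~A. Brix, T.~M. Carlsen, and S.~Eilers. Conjugacy of local homeomorphisms via groupoids and C*-algebras. \emph{Ergodic Theory Dynam. Systems}, 43:2516--2537, 2023.

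\bibitem{BCGW} G.~Boava, G.~G. de~Castro, D.~Gon\c{c}alves, and D.~W. van Wyk. C*-algebras of one-sided subshifts over arbitrary alphabets. arXiv:2312.17644.

\bibitem{BBG} M.~Boyle, J.~Buzzi, and R.~G\'omez. Almost isomorphism for countable state Markov shifts. \emph{J. Reine Angew. Math.}, 592:23--47, 2006.

\bibitem{BrixCarlsen} K.~A. Brix and T.~M. Carlsen. C*-algebras, groupoids and covers of shift spaces. \emph{Trans. Amer. Math. Soc. Ser. B}, 7:134--185, 2020.

\bibitem{CDM} R.~Camerlo, U.~B. Darji, and A.~Marcone. Classification problems in continuum theory. \emph{Trans. Amer. Math. Soc.}, 357:4301--4328, 2005.

\bibitem{Clemens} J.~D. Clemens. Isomorphism of subshifts is a universal countable Borel equivalence relation. \emph{Israel J. Math.}, 170:113--123, 2009.

\bibitem{FTT} I.~Farah, A.~S. Toms, and A.~T\"ornquist. Turbulence, orbit equivalence, and the classification of nuclear C*-algebras. \emph{J. Reine Angew. Math.}, 688:101--146, 2014.

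\bibitem{FLR} V.~Ferenczi, A.~Louveau, and C.~Rosendal. The complexity of classifying separable Banach spaces up to isomorphism. \emph{J. Lond. Math. Soc. (2)}, 79:323--345, 2009.

\bibitem{FRW} M.~Foreman, D.~J. Rudolph, and B.~Weiss. The conjugacy problem in ergodic theory. \emph{Ann. of Math. (2)}, 173:1529--1586, 2011.

\bibitem{Gao} S.~Gao. \emph{Invariant descriptive set theory}. CRC Press, 2009.

\bibitem{Jech} T.~Jech. \emph{Set theory}. Third edition, Springer, 2003.

\bibitem{Kechris} A.~S. Kechris. \emph{Classical descriptive set theory}. Graduate Texts in Mathematics 156, Springer, 1995.

\bibitem{Li} R.~Li. The conjugacy relation on one-sided subshifts is non-treeable. arXiv:2603.04776.

\bibitem{LR} A.~Louveau and C.~Rosendal. Complete analytic equivalence relations. \emph{Trans. Amer. Math. Soc.}, 357:4839--4866, 2005.

\bibitem{OTW} W.~Ott, M.~Tomforde, and P.~N. Willis. \emph{One-sided shift spaces over infinite alphabets}. New York J. Math. Monographs 5, 2014.

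\bibitem{Rosendal} C.~Rosendal. Cofinal families of Borel equivalence relations and quasiorders. \emph{J. Symbolic Logic}, 70:1325--1340, 2005.

\bibitem{Sabok} M.~Sabok. Completeness of the isomorphism problem for separable C*-algebras. \emph{Invent. Math.}, 204:833--868, 2016.

\bibitem{Wagoner} J.~B. Wagoner. Markov partitions and $K_2$. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 65:91--129, 1987.

\bibitem{Williams} R.~F. Williams. Classification of subshifts of finite type. \emph{Ann. of Math. (2)}, 98:120--153, 1973. Errata, 99:380--381, 1974.

\bibitem{Zielinski} J.~Zielinski. The complexity of the homeomorphism relation between compact metric spaces. \emph{Adv. Math.}, 291:635--645, 2016.

\end{thebibliography}

\end{document}
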